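\documentclass{article}
\usepackage[a4paper, total={6in, 9.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\WW}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\title{Hydrodynamics and fluctuations of the time-reversed\\ exclusion process with open boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
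We study the time reversal of the boundary driven symmetric exclusion process, in a smooth domain of any dimension and arbitrarily far from equilibrium. For every sequence of initial configurations with a limiting profile, we prove that the density follows the nonlocal adjoint hydrodynamic equation postulated in Macroscopic Fluctuation Theory. We also identify the jump rates to order $1/N$ along the evolution, and we show that the density fluctuations converge to a generalized Ornstein--Uhlenbeck process.
\end{abstract}

\section{Introduction}

A stationary Markov process observed backwards in time is again a Markov process, called the \emph{adjoint} process. In equilibrium the two coincide, so a spontaneous fluctuation is created along the reversal of the path by which it relaxes. This is the Onsager--Machlup principle. When a lattice gas is in contact with reservoirs of different densities, it carries a current and the two processes differ. It is then the adjoint process that tells how the system arrived at its present state.

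The Macroscopic Fluctuation Theory (MFT) of Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim is built on this observation. One of its basic hypotheses, stated in assumption 3 of \cite{MFT02} and kept in the review \cite{MFT15}, is that \emph{the adjoint process has a hydrodynamic limit}. The generalized Onsager--Machlup principle and the nonlinear fluctuation--dissipation relation are derived from it. The theory also predicts the limiting equation. For the symmetric simple exclusion process (SSEP) it is
\begin{equation}\label{mft}
\partial_t\rho=-\Delta\rho+2\dv\Big(\chi(\rho)\nabla\frac{\delta V}{\delta\rho}\Big),\qquad \chi(\rho)=\rho(1-\rho),
\end{equation}
where $V$ is the large deviation functional of the stationary state; see \cite[(2.16)]{MFT02}. Out of equilibrium $V$ is nonlocal, and so is \eqref{mft}. The question addressed in this article is whether the adjoint of the SSEP really obeys this equation.

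Let us review what is known. The hypothesis was verified in \cite{MFT02} for the zero range process, whose stationary state is a product measure and whose adjoint is explicit and local. The stationary state of the SSEP has instead long-range correlations \cite{Spohn}. For the forward process, the hydrodynamic limit and the fluctuations are well understood \cite{ELS,LMO}. In dimension one, $V$ was computed by Derrida, Lebowitz and Speer \cite{DLS}. The closest work to ours is \cite{MFT03}, where \eqref{mft} is solved in dimension one and the reversed solution is shown to be optimal for the dynamical rate function; see \cite{BEL} for weak reservoirs. The identification of this solution with the hydrodynamic limit of the adjoint process is presented in \cite{MFT03} as heuristic. Dynamical and static large deviation principles have been proved in \cite{MFT03,BG}, and in higher dimensions in \cite{FLM,Farfan}. They concern macroscopic sets of configurations, and for $d\geq2$ they give $V$ only through a variational problem over paths. To our knowledge, the hydrodynamic limit of the adjoint SSEP has not been proved in any dimension, and nothing is known about its fluctuations.

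The main difficulty is that the jump rates of the adjoint process are ratios of stationary probabilities of single configurations. They depend on the whole configuration, and the drift is determined by their term of order $1/N$. A large deviation principle gives probabilities only up to a factor $e^{o(N^d)}$, and for $d\ge2$ there is no matrix product formula. Hence the usual first step, computing the action of the generator on the density, cannot be carried out.

We proceed in the opposite order. We first solve a forward--backward system for a density $\rho$ and a potential $\varphi$. It is a form of the Hamilton equations of \cite{MFT02}, and it has the structure of a monotone mean field game \cite{LL}. We then compare the adjoint process with the weakly asymmetric exclusion process driven by $\varphi$. The stationary measure enters the Radon--Nikodym derivative only at the initial and final times, and duality allows us to replace it by a product measure placed in the far future. By the super-exponential estimate of Kipnis, Olla and Varadhan \cite{KOV}, what remains is a constant minus a square. Hence the relative entropy of the two processes is $o(N^d)$. This gives the hydrodynamic limit, the asymptotics of the rates, and uniqueness for the forward--backward system.

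For the fluctuations we show that the Laplace transforms of the adjoint process have no zeros in a fixed complex neighbourhood of the origin. Here we use the fact, due to Borcea, Br\"and\'en and Liggett \cite{BBL,BB}, that symmetric exclusion preserves zero-free regions of generating polynomials; see \cite{LV} for births and deaths. Deducing a central limit theorem from such a property is a classical idea \cite{IS,Bryc}. The covariance is then found by linearizing the forward--backward system.

In summary, we prove the hypothesis of MFT for the SSEP in every dimension, with no smallness condition on the driving and no regularity condition on the initial profile. We also prove the corresponding central limit theorem. The proof uses the concavity of $\chi$ and the absence of a bulk field. With a strong bulk field optimal paths need not be unique \cite{Lagr}, and one should not expect the same statement for every initial profile. We do not treat that case.

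The article is organized as follows. Section \ref{s:model} contains the model and the results. The hydrodynamic limit is proved in Section \ref{s:hydro} and the fluctuations in Section \ref{s:fluct}. These proofs use the probabilistic estimates of Section \ref{s:aux} and the analytic results of Section \ref{s:pde}. The appendices contain a maximum principle and a replacement lemma.

\section{The model and statement of results}\label{s:model}

\subsection{The model and its time reversal}

Let $d\geq1$ and let $\Omega\subset\RR^d$ be a bounded domain with smooth boundary. The reservoir densities are given by a Lipschitz function $b:\RR^d\to[\kappa,1-\kappa]$, with $\kappa>0$, whose restriction to $\partial\Omega$ is smooth. Only the values of $b$ outside $\Omega$ enter the dynamics, so we take $b$ harmonic in $\Omega$. Set $\beta=\log(b/(1-b))$.

Let $\Lambda_N=\{x\in\mathbb Z^d:x/N\in\Omega\}$ and write $x\sim y$ for nearest neighbours. Let $\partial\Lambda_N$ be the set of sites of $\Lambda_N$ with a neighbour outside $\Lambda_N$. For a function $g$ on $\RR^d$ and a configuration $\eta\in\{0,1\}^{\Lambda_N}$ we write
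\[
g_x=g(x/N),\qquad g\cdot\eta=\sum_{x\in\Lambda_N}g_x\,\eta(x).
\]
We adopt the convention $\eta(y)=b_y$ for $y\notin\Lambda_N$. The SSEP with open boundary, in the diffusive time scale, has generator
\begin{align*}
L_NF(\eta)={}&N^2\sum_{\{x,y\}\subset\Lambda_N,\;x\sim y}\big[F(\eta^{x,y})-F(\eta)\big]\\
&+N^2\sum_{x\in\Lambda_N,\;y\notin\Lambda_N,\;x\sim y}\big[b_y(1-\eta(x))+(1-b_y)\eta(x)\big]\big[F(\eta^x)-F(\eta)\big].
\end{align*}
Here $\eta^{x,y}$ is obtained by exchanging $\eta(x)$ and $\eta(y)$, and $\eta^x$ by flipping $\eta(x)$. We denote by $c(\eta,\xi)$ the jump rates, by $P_t(\eta,\xi)$ the transition probabilities and by $\mu=\mu_N$ the unique stationary measure.

The \emph{adjoint process} is the Markov chain with rates and transition probabilities
\[
c^*(\eta,\xi)=\frac{\mu(\xi)}{\mu(\eta)}\,c(\xi,\eta),\qquad P^*_t(\eta,\xi)=\frac{\mu(\xi)}{\mu(\eta)}\,P_t(\xi,\eta).
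\]
Its law starting from $\eta$ is $\PP^*_\eta$, with expectation $\EE^*_\eta$. Thus $\PP^*_\mu$ is the time reversal of the stationary SSEP. By stationarity,
\begin{equation}\label{total}
\sum_{\xi\ne\eta} c^*(\eta,\xi)=\sum_{\xi\ne\eta} c(\eta,\xi)\le CN^{d+2}.
\end{equation}
Constants denoted by $C$ never depend on $N$ or on the configuration.

\subsection{The adjoint hydrodynamic equation}

Let $\cM$ be the set of measurable $\gamma:\Omega\to[0,1]$, with the weak topology of $L^2(\Omega)$. It is compact and metrizable. We write $\ip{\cdot}{\cdot}$ for the inner product of $L^2(\Omega)$. The empirical density $\pi^N(\eta)\in\cM$ is the function $u\mapsto\eta(\lfloor Nu\rfloor)$, and $\pi^N_t=\pi^N(\eta_t)$. A sequence of configurations $\eta^N$ is \emph{associated to} $\gamma\in\cM$ if $\pi^N(\eta^N)\to\gamma$. Every $\gamma$ has such a sequence.

Fix $p>d+2$. Let $\LL$ and $\WW$ be the spaces of functions on $[0,\infty)\times\Omega$ with finite norms
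\[
\|g\|_{\LL}=\sup_{t\ge0}\|g\|_{L^p((t,t+1)\times\Omega)},\qquad
\|w\|_{\WW}=\|w\|_\LL+\|\partial_tw\|_\LL+\|\nabla w\|_\LL+\|\nabla^2w\|_\LL ,
\]
where the elements of $\WW$ are required to vanish on $\partial\Omega$. If $w\in\WW$, then $w$ and $\nabla w$ are bounded and H\"older continuous, with norms at most $C\|w\|_\WW$ \cite[Lemma II.3.3]{LSU}.

Let $\mathcal S$ be the space of functions in $C^\infty(\overline\Omega)$ that vanish on $\partial\Omega$, extended by zero outside $\Omega$. Given a bounded vector field $J$, we say that a bounded, weakly continuous $m$ solves $\partial_tm=\Delta m-\dv J$ with zero boundary values if
\begin{equation}\label{weak}
\ip{m_t}{G}=\ip{m_0}{G}+\int_0^t\big\{\ip{m_s}{\Delta G}+\ip{J_s}{\nabla G}\big\}\,ds\qquad\text{for all }t\geq0,\ G\in\mathcal S .
\end{equation}

\begin{definition}\label{d:sol}
Let $\gamma\in\cM$. A pair $(\rho,\varphi)$ with $\rho\in C([0,\infty),\cM)$ and $\varphi-\beta\in\WW$ is a solution of
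\begin{equation}\label{sys}
\begin{cases}
\partial_t\rho=\Delta\rho-2\dv(\chi(\rho)\nabla\varphi),\\
\partial_t\varphi+\Delta\varphi+\chi'(\rho)|\nabla\varphi|^2=0,\\
\rho_0=\gamma,\qquad \rho=b\ \text{ and }\ \varphi=\beta\ \text{ on }\partial\Omega,
\end{cases}
\end{equation}
if $\rho_0=\gamma$, the function $m=\rho-b$ satisfies \eqref{weak} with $J=2\chi(\rho)\nabla\varphi$, and the second equation holds almost everywhere.
\end{definition}

The equation for $\varphi$ runs backwards in time, and boundedness takes the place of a terminal condition. The next result shows that \eqref{sys} is the equation predicted by MFT.

\begin{proposition}\label{p:eq}
For every $\gamma\in\cM$, the system \eqref{sys} has a unique solution. Set $\Phi[\gamma]=\varphi_0$.
\begin{enumerate}
\item The map $\Phi:\cM\to C^1(\overline\Omega)$ is continuous, $\varphi_t=\Phi[\rho_t]$ for all $t$, and $\rho_t\to b$ as $t\to\infty$.
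\item There is a continuous concave $U:\cM\to\RR$ with $\max_\eta|N^{-d}\log\mu_N(\eta)-U(\pi^N(\eta))|\to0$. Its derivative is $\Phi$, in the sense that
\begin{equation}\label{deriv}
\ip{\Phi[\gamma']}{\gamma'-\gamma}\le U(\gamma')-U(\gamma)\le\ip{\Phi[\gamma]}{\gamma'-\gamma}.
\end{equation}
\item Under $\mu_N$, the large deviation functional of $\pi^N$ at speed $N^d$ is
\[
V(\gamma)=\int_\Omega\{\gamma\log\gamma+(1-\gamma)\log(1-\gamma)\}\,du-U(\gamma).
\]
\end{enumerate}
\end{proposition}

Thus $\delta V/\delta\rho=\log\frac{\rho}{1-\rho}-\Phi[\rho]$. Since $\chi(\rho)\nabla\log\frac\rho{1-\rho}=\nabla\rho$, the autonomous nonlocal equation
\begin{equation}\label{adj}
\partial_t\rho=\Delta\rho-2\dv\big(\chi(\rho)\nabla\Phi[\rho]\big)
\end{equation}
satisfied by $\rho$ is exactly \eqref{mft}. For $d=1$, the substitution $F=e^\varphi/(1+e^\varphi)$ turns \eqref{sys} into \cite[(B.3)]{MFT02}, up to a factor $2$ in the time scale.

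\subsection{Hydrodynamic limit}

In the rest of this section $\gamma\in\cM$ and $T>0$ are arbitrary, $\eta^N$ is any sequence associated to $\gamma$, and $(\rho,\varphi)$ is the solution of \eqref{sys}.

\begin{theorem}[Adjoint hydrodynamics]\label{t:hydro}
Under $\PP^*_{\eta^N}$, the process $\pi^N_t$ converges in probability to $\rho_t$, uniformly in $t\in[0,T]$.
\end{theorem}

By conditioning on the configuration at time zero we obtain the generalized Onsager--Machlup principle.

\begin{corollary}
Let $(\eta_t)_{t\in\RR}$ be the stationary SSEP. Let $A_N$ be non-empty sets of configurations such that every sequence $\eta^N\in A_N$ is associated to $\gamma$. Conditionally on $\{\eta_0\in A_N\}$, the process $\pi^N(\eta_{-t})$ converges in probability to $\rho_t$, uniformly in $t\in[0,T]$.
\end{corollary}

The next theorem says that the adjoint process is weakly asymmetric, and identifies its field. Write the rate of an exchange across the bond $\{x,x+e_i\}\subset\Lambda_N$ as
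\[
N^2\,\frac{\mu_N(\eta^{x,x+e_i})}{\mu_N(\eta)}=\Big(N+\tfrac12E^N_{x,i}(\eta)\Big)^2,\qquad E^N_{x,i}>-2N .
\]

\begin{theorem}[Jump rates]\label{t:rates}
With the sum running over all bonds of $\Lambda_N$,
\[
\lim_{N\to\infty}\EE^*_{\eta^N}\int_0^T\frac1{N^d}\sum_{x,i}\Big|E^N_{x,i}(\eta_t)-\big(\eta_t(x)-\eta_t(x+e_i)\big)\,\partial_i\Phi[\rho_t]\big(\tfrac xN\big)\Big|^2dt=0 .
\]
\end{theorem}

\subsection{Fluctuations}

The density fluctuation field of the adjoint process acts on $f\in C_c^\infty(\Omega)$ by
\[
Y^N_t(f)=N^{-d/2}\big(f\cdot\eta_t-\EE^*_{\eta^N}[f\cdot\eta_t]\big).
\]
To describe its limit we linearize \eqref{sys} around $(\rho,\varphi)$:
\begin{equation}\label{lin}
\begin{cases}
\partial_tm=\Delta m-2\dv\big(\chi'(\rho)\,m\nabla\varphi+\chi(\rho)\nabla k\big),\\
\partial_tk+\Delta k+2\chi'(\rho)\nabla\varphi\cdot\nabla k=2|\nabla\varphi|^2m .
\end{cases}
\end{equation}
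Let $0\le r\le\tau$ and $f\in C^\infty_c(\Omega)$. A \emph{solution on $[r,\infty)$ with source $(\tau,f)$} is a pair $(m,k)$ with the following properties. The function $m$ is bounded and solves the first equation in the sense of \eqref{weak}, from time $r$. The function $k-f\mathbf 1_{\{t<\tau\}}$ belongs to the space $\WW$ over $[r,\infty)$, and the second equation holds almost everywhere. In particular $k_{\tau-}=k_\tau+f$ if $r<\tau$. When $f=0$ we speak of a solution without source.

\begin{proposition}\label{p:lin}
There is a unique solution of \eqref{lin} on $[r,\infty)$ with source $(\tau,f)$ and $m_r=0$. Set $\Gamma_{r,\tau}f=k_r$ for $r<\tau$, and $\Gamma_{\tau,\tau}f=f$. Then every solution $(m',k')$ on $[r,\infty)$ without source satisfies
\begin{equation}\label{dual}
\ip{f}{m'_\tau}=\ip{\Gamma_{r,\tau}f}{m'_r}.
\end{equation}
\end{proposition}

So $\Gamma_{r,\tau}$ is the transpose of the propagator of the linearized equation.

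\begin{theorem}[Fluctuations]\label{t:fluct}
For all $f_1,\dots,f_n\in C_c^\infty(\Omega)$, the process $(Y^N_t(f_j))_{j\le n}$ converges in law under $\PP^*_{\eta^N}$, in the Skorohod space $D([0,T],\RR^n)$. The limit is the continuous, centered Gaussian process with covariance
\begin{equation}\label{cov}
\EE[Y_t(f)Y_s(g)]=2\int_0^{s\wedge t}\big\langle\chi(\rho_r)\nabla\Gamma_{r,t}f,\nabla\Gamma_{r,s}g\big\rangle\,dr .
\end{equation}
\end{theorem}

This is the generalized Ornstein--Uhlenbeck process formally given by $Y_0=0$ and $dY_t=\mathcal A_tY_t\,dt+\dv(\sqrt{2\chi(\rho_t)}\,dW_t)$. Here $\mathcal A_t$ is the linearization of \eqref{adj} at $\rho_t$, and $dW$ is a vector-valued space-time white noise.

\section{Proof of Theorems \ref{t:hydro} and \ref{t:rates}}\label{s:hydro}

For later use we allow a tilt at one time. Fix $\tau\geq0$ and $f\in C_c^\infty(\Omega)$, with $f=0$ if $\tau=0$. A \emph{solution of \eqref{sys} with source $(\tau,f)$} is defined as in Definition \ref{d:sol}, except that now
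\[
\varphi=\beta+f\mathbf 1_{\{t<\tau\}}+w,\qquad w\in\WW,
\]
and $\partial_t\varphi$ means $\partial_tw$. Solutions exist by Proposition \ref{p:exist}. Throughout this section $(\rho,\varphi)$ is any one of them.

\subsection{A weakly asymmetric process}

Choose smooth functions $w^N$ on $[0,\infty)\times\overline\Omega$, vanishing on $\partial\Omega$, that converge to $w$ in $W^{2,1}_p((0,T)\times\Omega)$ for every $T$. They can be obtained by mollifying in time and applying the Dirichlet heat semigroup. Repeating terms of the sequence if necessary, we may assume that their derivatives of order at most three are $O(\log N)$ on bounded time intervals.

Extend $w^N$ by zero outside $\Omega$ and set $\varphi^N=\beta+f\mathbf 1_{\{t<\tau\}}+w^N$. On bounded time intervals these functions are uniformly Lipschitz in space, and $(\varphi^N,\nabla\varphi^N)\to(\varphi,\nabla\varphi)$ uniformly in $\Omega$. Define
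\[
\psi_t(\eta)=e^{\varphi^N_t\cdot\eta},\qquad v_t(\eta)=\log\mu(\eta)-\varphi^N_t\cdot\eta .
\]
Let $\QQ_\eta$ be the law of the chain started from $\eta$ with rates $q_t(\eta,\xi)=c(\xi,\eta)\psi_t(\xi)/\psi_t(\eta)$. Since $(1-b_y)e^{\beta_y}=b_y$, a particle jumps from $x$ to $y\sim x$ at rate
\[
N^2\eta(x)(1-\eta(y))\,e^{\varphi^N_{t,y}-\varphi^N_{t,x}},
\]
also when one of the two sites lies outside $\Lambda_N$. Let $\sum_{(x,y)}$ denote the sum over ordered pairs of neighbours, at least one of which is in $\Lambda_N$. Put
\[
\cV_t(\eta)=\partial_tw^N_t\cdot\eta+N^2\sum_{(x,y)}\eta(x)(1-\eta(y))\big(e^{\varphi^N_{t,y}-\varphi^N_{t,x}}-1\big).
\]
We have $c^*(\eta,\xi)/q_t(\eta,\xi)=e^{v_t(\xi)-v_t(\eta)}$. By \eqref{total}, the second term of $\cV_t$ is the total jump rate of $\QQ$ minus that of $\PP^*$. Girsanov's formula therefore gives, for paths on $[0,T]$ with $T\ge\tau$,
\begin{equation}\label{RN}
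e^{f\cdot\eta_\tau}\,\frac{d\PP^*_\eta}{d\QQ_\eta}=\exp\Big\{v_T(\eta_T)-v_0(\eta)+\int_0^T\cV_t(\eta_t)\,dt\Big\}.
\end{equation}
We also introduce the tilted law
\[
\PP^f_\eta=Z(\eta)^{-1}e^{f\cdot\eta_\tau}\,\PP^*_\eta,\qquad Z(\eta)=\EE^*_\eta[e^{f\cdot\eta_\tau}].
\]

We call a sequence $R_N$ of path measures \emph{dominated} if, for every $T$, we have $R_N\le e^{C_TN^d}\PP^*_\mu$ on the time interval $[0,T]$. By Lemma \ref{l:mem}, $|\log\mu|\le CN^d$. By Lemma \ref{l:exp}, the integral in \eqref{RN} is $O(N^d)$ uniformly over paths. Hence $\PP^*_{\eta^N}$, $\PP^f_{\eta^N}$ and $\QQ_{\eta^N}$ are dominated, for every sequence $\eta^N$.

\subsection{Tightness}

\begin{lemma}\label{l:tight}
Under a dominated sequence, the laws of $\pi^N$ are tight in $D([0,T],\cM)$, and all limit points are concentrated on continuous paths.
\end{lemma}

\begin{proof}
Let $g\in C_c^\infty(\Omega)$. For large $N$ and real $|z|\le N$, a Taylor expansion and a summation by parts give
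\begin{equation}\label{expm}
e^{-zg\cdot\eta}L_Ne^{zg\cdot\eta}\le C(|z|+z^2)N^d .
\end{equation}
Apply Doob's inequality to the corresponding exponential martingale, with $z=\pm h^{-1/2}$ and $h\le1$. For the stationary SSEP, the probability that $N^{-d}g\cdot\eta_t$ moves by more than $\delta$ from its initial value during an interval of length $h$ is then at most $2\exp\{N^d(C-\delta h^{-1/2})\}$.

The modulus of continuity is invariant under time reversal. So, under a dominated sequence, for every $\delta$ and all small $h$, the probability that the $h$-modulus of continuity of $\ip{\pi^N_t}{g}$ exceeds $4\delta$ tends to zero. This suffices, because $\cM$ is compact and countably many $g$ generate its topology.
\end{proof}

\subsection{Characterization of the limit points}

Let $H_T$ denote the relative entropy of path measures on $[0,T]$. For $\pi\in\cM$, extended by zero, let $\pi^\epsilon(u)$ be the average of $\pi$ over $u+[-\epsilon,\epsilon]^d$. The map $\pi\mapsto\pi^\epsilon$ is continuous from $\cM$ to $C(\overline\Omega)$. Fix a sequence $\eta^N$ associated to $\gamma$.

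\begin{lemma}\label{l:char}
If $R_N$ is dominated and $H_T(R_N|\QQ_{\eta^N})=o(N^d)$, then $\pi^N\to\rho$ in $R_N$-probability, uniformly on $[0,T]$. In particular, this holds for $R_N=\QQ_{\eta^N}$.
\end{lemma}

\begin{proof}
For $G\in\mathcal S$, let $M_t$ be the Dynkin martingale of $N^{-d}G\cdot\eta_t$ under $\QQ_{\eta^N}$. Its jumps are $O(N^{-d-1})$ and occur at total rate $O(N^{d+2})$. The exponential martingale inequality gives $\QQ_{\eta^N}(|M_t|>\delta)\le2e^{-c_\delta N^d}$ with $c_\delta>0$. By the entropy inequality, $R_N(|M_t|>\delta)\to0$.

Take a limit point given by Lemma \ref{l:tight}. Use \eqref{expb} for the integral term of $M_t$, and let $N\to\infty$ and then $\epsilon\to0$. We find that, almost surely, $\pi_0=\gamma$ and $\pi-b$ satisfies \eqref{weak} with $J=2\chi(\pi)\nabla\varphi$. This holds first for countably many $t$ and $G$, and then for all of them by density. By Lemma \ref{l:FP}, $\pi=\rho$.
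\end{proof}

The next proposition is the central step.

\begin{proposition}\label{p:ent}
For every $T$, $H_T(\PP^f_{\eta^N}|\QQ_{\eta^N})=o(N^d)$. Consequently $\pi^N\to\rho$ in $\PP^f_{\eta^N}$-probability, uniformly on $[0,T]$.
\end{proposition}

\begin{proof}
We may assume $T\geq\tau$. Let $S>T$ be large and let $\nu=\psi_S/\Xi$ be the product probability measure proportional to $\psi_S$. For large $N$ its densities lie in $[\kappa',1-\kappa']$, where $\kappa'\in(0,\kappa]$ depends on $\sup|\varphi|$ but not on $S$. Let $\vartheta=\vartheta(S-T)$ be given by Lemma \ref{l:mem}, so that
\begin{equation}\label{sand}
\tfrac12e^{-\vartheta N^d}\le\frac{\nu P_{S-T}(\xi)}{\mu(\xi)}=\EE^*_\xi\Big[\frac\nu\mu(\eta_{S-T})\Big]\le2e^{\vartheta N^d}\qquad\text{for all }\xi .
\end{equation}
Write $I_{s,t}=\int_s^t\fa(r)\,dr$, with $\fa$ defined in \eqref{defa}.

\emph{Upper bound.} Apply \eqref{RN} on the interval $[T,S]$, where there is no source. Together with \eqref{sand}, it gives
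\[
e^{v_T(\xi)}\le2e^{\vartheta N^d}\,\Xi^{-1}\,E_{\QQ}\Big[\exp\int_T^S\cV_t(\eta_t)\,dt\,\Big|\,\eta_T=\xi\Big].
\]
Now use \eqref{expa} for the solution shifted by $T$. The quadratic term there is non-positive. The error is bounded, and it is super-exponentially small under any dominated sequence. Choosing $\xi$ to maximize $v_T$, we get
\begin{equation}\label{up}
\max_\xi v_T(\xi)\le-\log\Xi+N^d\big(I_{T,S}+\vartheta+o(1)\big).
\end{equation}

\emph{Lower bound.} By the Markov property at time $T$, \eqref{sand} and \eqref{RN},
\[
2e^{\vartheta N^d}Z(\eta^N)\ge\EE^*_{\eta^N}\Big[e^{f\cdot\eta_\tau}\frac\nu\mu(\eta_S)\Big]
=e^{-v_0(\eta^N)}\,\Xi^{-1}E_{\QQ_{\eta^N}}\Big[\exp\int_0^S\cV_t(\eta_t)\,dt\Big].
\]
Under $\QQ_{\eta^N}$ we have $\pi^N\to\rho$ by Lemma \ref{l:char}. So the quadratic term in \eqref{expa} vanishes as $N\to\infty$ and then $\epsilon\to0$. Jensen's inequality yields
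\begin{equation}\label{low}
v_0(\eta^N)+\log Z(\eta^N)\ge-\log\Xi+N^d\big(I_{0,S}-\vartheta-o(1)\big).
\end{equation}

Insert \eqref{up} and \eqref{low} into \eqref{RN}. For every path on $[0,T]$,
\[
\frac1{N^d}\log\frac{d\PP^f_{\eta^N}}{d\QQ_{\eta^N}}\le\frac1{N^d}\int_0^T\cV_t(\eta_t)\,dt-I_{0,T}+2\vartheta+o(1).
\]
Take the expectation under the dominated sequence $\PP^f_{\eta^N}$, and use the sign in \eqref{expa} once more. This gives $\limsup_NN^{-d}H_T\le2\vartheta(S-T)$. Let $S\to\infty$. The last claim follows from Lemma \ref{l:char}.
\end{proof}

\subsection{Conclusion of the proofs}

Proposition \ref{p:ent} applies to every solution, whereas $\PP^f_{\eta^N}$ does not depend on the solution. Hence $\rho$ is unique, and by Lemma \ref{l:HJ} so is $\varphi$. From now on in this section $f=0$ and $\tau=0$. Proposition \ref{p:ent} then gives Theorem \ref{t:hydro}.

\begin{proof}[Proof of Theorem \ref{t:rates}]
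For positive $a,a'$ we have $a\log(a/a')-a+a'\ge(\sqrt a-\sqrt{a'})^2$. The formula for the relative entropy of jump processes therefore gives
\[
H_T(\PP^*_{\eta^N}|\QQ_{\eta^N})\ge\EE^*_{\eta^N}\int_0^T\sum_{\xi\neq\eta_t}\Big(\sqrt{c^*(\eta_t,\xi)}-\sqrt{q_t(\eta_t,\xi)}\Big)^2dt .
\]
For $\xi=\eta^{x,x+e_i}\ne\eta$ we have $\sqrt{c^*}=N+\frac12E^N_{x,i}(\eta)$ and, uniformly,
\[
\sqrt{q_t}=N+\tfrac12\big(\eta(x)-\eta(x+e_i)\big)\partial_i\varphi_t(x/N)+o(1).
\]
Bonds with $\eta(x)=\eta(x+e_i)$ contribute zero to the sum in the theorem. By uniqueness and invariance under time shifts, $\varphi_t=\Phi[\rho_t]$. The result follows from Proposition \ref{p:ent}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:eq}]
Let $\gamma_n\to\gamma$, with solutions $(\rho^n,\varphi^n)$. Along a subsequence, $\rho^n$ converges weakly-$*$. By the continuity statements in Lemmas \ref{l:HJ} and \ref{l:FP}, the pairs converge to a solution with initial profile $\gamma$. By uniqueness, $\Phi[\gamma_n]\to\Phi[\gamma]$ in $C^1(\overline\Omega)$.

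Now take $T=0$ in \eqref{up} and \eqref{low}, and note that $N^{-d}\log\Xi\to\int_\Omega\log(1+e^{\varphi_S})\,du$. All limit points of $N^{-d}v_0(\eta^N)$ and of $N^{-d}\max v_0$ lie in one interval of length $2\vartheta(S)$, which does not depend on the sequence $\eta^N$. Letting $S\to\infty$, we see that the two sequences have a common limit. Hence $U(\gamma)=\lim N^{-d}\log\mu(\eta^N)$ is well defined.

Evaluating $v_0$ along a sequence associated to $\gamma'$ gives the right inequality in \eqref{deriv}. Exchanging $\gamma$ and $\gamma'$ gives the left one. So $U$ is concave and continuous. The convergence is uniform because it holds along every associated sequence and $\cM$ is compact. Item 3 follows from item 2, the large deviation principle for the uniform measure on configurations, and Varadhan's lemma.

Finally, Lemma \ref{l:mem} gives $P^*_t(\eta,\xi)\le2e^{\vartheta(t)N^d}\mu(\xi)$. By Theorem \ref{t:hydro} and the large deviation upper bound, $V(\rho_t)\le\vartheta(t)\to0$. A direct computation shows that $(b,\beta)$ is a stationary solution of \eqref{sys}, so $V(b)=0$. Since $V$ is non-negative, strictly convex and lower semicontinuous, $\rho_t\to b$.
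\end{proof}

\section{Proof of Theorem \ref{t:fluct}}\label{s:fluct}

By Proposition \ref{p:LY} and Cauchy's estimates, every joint cumulant of order $j\ge2$ of variables of the form $Y^N_t(f)$ is
\begin{equation}\label{cum}
O(N^{-d(j-2)/2}),
\end{equation}
uniformly in the times involved.

\subsection{Tightness}

Fix $f\in C_c^\infty(\Omega)$ and $|t-s|\le1$. Put $\delta=|t-s|^{1/2}+N^{-1}$ and
\[
K(z)=N^{-d}\log\EE^*_{\eta^N}\big[e^{z(f\cdot\eta_t-f\cdot\eta_s)}\big].
\]
Let $n=\min\{N,|t-s|^{-1/2}\}$. We use Jensen's inequality with exponent $n$, then the bound $\PP^*_{\eta^N}\le e^{CN^d}\PP^*_\mu$, then time reversal and \eqref{expm}. For real $|z|\le1$ this gives
\[
K(z)\le n^{-1}\big(C+Cn^2|t-s|\big)\le C\delta .
\]
By Proposition \ref{p:LY}, $K$ is analytic and bounded in a fixed disc, so $K(z)+K(-z)=K''(0)z^2+O(z^4)$. Taking $z$ to be a small multiple of $\delta^{1/4}$, we obtain
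\[
\operatorname{Var}\big(Y^N_t(f)-Y^N_s(f)\big)=K''(0)\le C\delta^{1/2}.
\]
Together with \eqref{cum}, this shows that for every $j\ge2$ the $j$-th cumulant of the increment is $O(\delta^{j/6})$. Therefore, for every integer $l\ge1$,
\[
\EE^*_{\eta^N}\big|Y^N_t(f)-Y^N_s(f)\big|^{2l}\le C_l\,\delta^{l/3}.
\]

If $|t-s|\ge N^{-d-3}$, then $\delta\le2|t-s|^{1/(d+3)}$. By the Kolmogorov--Centsov criterion, with $l$ large, the linear interpolation of $Y^N(f)$ on the grid of mesh $N^{-d-3}$ is tight in $C([0,T])$.

By \eqref{total}, the number of jumps in a grid interval is dominated by a Poisson variable of mean $C/N$. So, with probability $1-O(1/N)$, no grid interval meeting $[0,T]$ contains $d+4$ jumps. Each jump changes $Y^N(f)$ by $O(N^{-d/2})$, and the centering varies by $O(N^{-d/2})$ over a grid interval. Thus $Y^N(f)$ is uniformly close to its interpolation, in probability. This proves tightness and the continuity of the limit points.

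\subsection{Characterization of the limit points}

By \eqref{cum}, all cumulants of order at least three vanish in the limit. It remains to find the limit of the covariance. Fix $f,g\in C_c^\infty(\Omega)$ and $s,\tau>0$, and set
\[
F_N(z)=\frac{\EE^*_{\eta^N}\big[N^{-d}(g\cdot\eta_s)\,e^{zf\cdot\eta_\tau}\big]}{\EE^*_{\eta^N}\big[e^{zf\cdot\eta_\tau}\big]},
\qquad\text{so that}\qquad F_N'(0)=\EE^*_{\eta^N}\big[Y^N_\tau(f)Y^N_s(g)\big].
\]
By Proposition \ref{p:LY}, the functions $F_N$ are analytic and uniformly bounded in a fixed disc around $0$. For real $z$, Proposition \ref{p:ent} gives $F_N(z)\to\ip{g}{\rho^z_s}$, where $(\rho^z,\varphi^z)$ is the solution with source $(\tau,zf)$. By Vitali's theorem,
\[
\lim_{N\to\infty}F'_N(0)=\frac d{dz}\Big|_{z=0}\ip{g}{\rho^z_s}.
\]
By Lemma \ref{l:cov}, this is the right-hand side of \eqref{cov} with $t=\tau$. The method of moments completes the proof.\qed

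\section{Auxiliary estimates}\label{s:aux}

The first estimate says that the SSEP forgets its initial state at the exponential scale, configuration by configuration.

\begin{lemma}\label{l:mem}
For all $\eta$, $\mu(\eta)\ge\kappa^{|\Lambda_N|}$. For each $\kappa'\in(0,\kappa]$ there are $t_0$ and a function $\vartheta$, with $\vartheta(t)\to0$ as $t\to\infty$, such that for all $t\geq t_0$ and all $N,\xi,\eta$,
\[
P_t(\xi,\eta)\le2e^{\vartheta(t)N^d}\mu(\eta),\qquad\mu(\eta)\le2e^{\vartheta(t)N^d}\nu P_t(\eta).
\]
Here $\nu$ is any product measure with densities in $[\kappa',1-\kappa']$.
\end{lemma}

For path functionals depending on $N$ and $\epsilon$, we write $X\simeq X'$ if $X-X'$ is bounded uniformly in $N$, $\epsilon$ and the path, and if for every $\delta>0$
\[
\limsup_{\epsilon\to0}\limsup_{N\to\infty}N^{-d}\log\PP^*_\mu\big(|X-X'|>\delta\big)=-\infty .
\]
The same limit then holds under any dominated sequence. In the setting of Section \ref{s:hydro}, let $L^\varphi_t$ be the generator with rates $q_t$, write $\pi^{N,\epsilon}_t=(\pi^N_t)^\epsilon$, and set
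\begin{equation}\label{defa}
\fa(t)=\ip{\rho_t}{\partial_tw_t}+\ip{\rho_t-b}{\Delta\varphi_t}-\ip{\nabla b}{\nabla\varphi_t}+\ip{\chi(\rho_t)}{|\nabla\varphi_t|^2}.
\end{equation}

\begin{lemma}\label{l:exp}
For every $T>0$ and $G\in\mathcal S$,
\begin{align}
\frac1{N^d}\int_0^T\cV_t(\eta_t)\,dt&\simeq\int_0^T\Big\{\fa(t)-\big\langle(\pi^{N,\epsilon}_t-\rho_t)^2,|\nabla\varphi_t|^2\big\rangle\Big\}dt,\label{expa}\\
\frac1{N^d}\int_0^TL^\varphi_t(G\cdot\eta_t)\,dt&\simeq\int_0^T\Big\{\ip{\pi^N_t-b}{\Delta G}+2\big\langle\chi(\pi^{N,\epsilon}_t)\nabla\varphi_t,\nabla G\big\rangle\Big\}dt.\label{expb}
\end{align}
\end{lemma}

The last estimate is a Lee--Yang property of the adjoint process.

\begin{proposition}\label{p:LY}
For each $n\ge1$ there are $\delta_n,C_n>0$ such that the following holds for all $N$, all $\eta$ and all times $t_1,\dots,t_n\geq 0$. If $h_j:\Lambda_N\to\mathbb C$ satisfy $|h_{j,x}|\le\delta_n$, then
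\[
\mathcal Z(h)=\EE^*_\eta\Big[\exp\sum_{j=1}^nh_j\cdot\eta_{t_j}\Big]\ne0,\qquad|\log\mathcal Z(h)|\le C_nN^d,
\]
for the analytic branch with $\log\mathcal Z(0)=0$. Moreover, for all $s\geq0$ and $x\in\Lambda_N$,
\begin{equation}\label{local}
\Big|\EE^*_\eta\Big[\eta_s(x)\exp\sum_{j=1}^nh_j\cdot\eta_{t_j}\Big]\Big|\le C_n|\mathcal Z(h)| .
\end{equation}
\end{proposition}

\subsection{Proof of Lemma \ref{l:mem}}

In the graphical construction, each bond of $\Lambda_N$ exchanges the values at its ends at rate $N^2$. Each bond from $x\in\Lambda_N$ to $y\notin\Lambda_N$ replaces $\eta(x)$, at rate $N^2$, by a new Bernoulli variable of mean $b_y$. Tracing all sites backwards in time, we obtain dual particles that move by stirring and are absorbed when they leave $\Lambda_N$. Hence
\begin{equation}\label{stir}
\nu P_t(\eta)=E\prod_{x\in\Lambda_N}r_x^{\eta(x)}(1-r_x)^{1-\eta(x)}
\end{equation}
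for every product measure $\nu$, including point masses. Here $r_x=b_y$ if the dual particle started at $x$ has been absorbed at $y$ by time $t$. Otherwise $r_x$ is the density of $\nu$ at its position. Taking $t=\infty$ gives $\mu(\eta)$, and so $\mu(\eta)\ge\kappa^{|\Lambda_N|}$.

Let $h_t(x)$ be the probability that one dual particle survives until time $t$, with $h_t=0$ outside $\Lambda_N$. Dynkin's formula for $|x/N|^2$ bounds the mean absorption time, so $h_t\le C_0/t$. For $A\subset\Lambda_N$ let $F_t(A)=\prod_{x\in A}h_t(x)$. Let $\widehat L$ be the generator of the set of dual particles, killed at the first absorption. Then
\[
(\partial_t-\widehat L)F_t(A)=N^2\sum_{\{x,y\}\subset A,\;x\sim y}\big(h_t(x)-h_t(y)\big)^2F_t(A\setminus\{x,y\})\ge0 .
\]
By Duhamel's formula, the probability that all particles started in $A$ survive is at most $F_t(A)$. This is a form of Liggett's correlation inequality \cite[Chapter VIII]{Liggett}.

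Put $n=|\Lambda_N|$ and, for $t\geq 2C_0$, $\delta=\log(2/\kappa')/\log(t/C_0)$. The probability that at least $\delta n$ particles survive is at most $2^n(C_0/t)^{\delta n}=(\kappa')^n$. Outside this event, the products in \eqref{stir} at times $t$ and $\infty$ differ in at most $\delta n$ factors. All factors are at most $1$, and those corresponding to $\mu$ or to the measure $\nu$ of the statement are at least $\kappa'$. Therefore
\[
P_t(\xi,\eta)\le(\kappa')^{-\delta n}\mu(\eta)+(\kappa')^n,\qquad\mu(\eta)\le(\kappa')^{-\delta n}\nu P_t(\eta)+(\kappa')^n .
\]
Both $\mu(\eta)$ and $\nu P_t(\eta)$ are at least $(\kappa')^n$, and $\delta\to0$ as $t\to\infty$. The lemma follows.\qed

\subsection{Proof of Lemma \ref{l:exp}}

For a bond $\{x,y\}$ meeting $\Lambda_N$, put $a=\varphi^N_{t,y}-\varphi^N_{t,x}=O(1/N)$ and $\sigma_{xy}=\eta(x)+\eta(y)-2\eta(x)\eta(y)$. The contributions of this bond to $\cV_t$ and to $L^\varphi_t(G\cdot\eta)$ are, respectively,
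\begin{gather*}
N^2\big[(\eta(x)-\eta(y))\sinh a+\sigma_{xy}(\cosh a-1)\big],\\
N^2(G_y-G_x)\big[(\eta(x)-\eta(y))\cosh a+\sigma_{xy}\sinh a\big].
\end{gather*}
With an error $O(1/N)$ per bond, we may keep only the terms of degree at most two in $a$ and $G_y-G_x$.

Let $g$ be $\varphi^N_t$ or $G$. Write $\eta=b+(\eta-b)$, and recall that $\eta-b$ vanishes outside $\Lambda_N$. A summation by parts gives
\begin{align*}
N^{2-d}\sum_{\{x,y\}}(\eta(x)-\eta(y))(g_y-g_x)={}&\ip{\pi^N(\eta)-b}{\Delta g}-\ip{\nabla b}{\nabla g}\\
&+N^{1-d}\sum_{x\in\partial\Lambda_N}\lambda_x(\eta(x)-b_x)+o(1),
\end{align*}
where $\lambda_x=N\sum_{y\sim x}(g_y-g_x)$ is bounded. The error is uniform because the derivatives of $g$ are $O(\log N)$. By Lemma \ref{l:RL}, the boundary sum can be dropped after integration in time.

In the terms containing $\sigma_{xy}$, the boundary bonds contribute $O(1/N)$ after division by $N^d$. For the other bonds $\sigma_{xy}=(\eta(x)-\eta(y))^2$, and Lemma \ref{l:RL} allows us to replace this by $2\chi(\pi^{N,\epsilon})$. Since $b$ is harmonic, $\ip{\nabla b}{\nabla G}=0$. This proves \eqref{expb}.

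As $\partial_tw^N\to\partial_tw$ and $\Delta\varphi^N\to\Delta\varphi$ in $L^1((0,T)\times\Omega)$, we also get
\[
\frac1{N^d}\int_0^T\cV_t\,dt\simeq\int_0^T\Big\{\fa+\ip{\pi^N-\rho}{\partial_tw+\Delta\varphi}+\ip{\chi(\pi^{N,\epsilon})-\chi(\rho)}{|\nabla\varphi|^2}\Big\}dt .
\]
By \eqref{sys}, $\partial_tw+\Delta\varphi=-\chi'(\rho)|\nabla\varphi|^2$. The local averages of this function converge to it in $L^1$. So we may replace $\pi^N$ by $\pi^{N,\epsilon}$ in the middle term, with an error that vanishes with $\epsilon$ uniformly over paths. The identity
\[
\chi(\pi)-\chi(\rho)-\chi'(\rho)(\pi-\rho)=-(\pi-\rho)^2
\]
now gives \eqref{expa}.\qed

\subsection{Proof of Proposition \ref{p:LY}}

Let $D$ be a closed disc in the open right half-plane, with centre $\zeta_0$ and radius $r>0$, that contains all values of $e^\beta$. Call $\ell:\{0,1\}\to\mathbb C$ \emph{admissible} if $\ell(0)+\zeta\ell(1)\ne0$ for all $\zeta\in D$. The admissible functions are the non-zero multiples of
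\[
\ell^s(0)=1-\zeta_0s/r,\qquad\ell^s(1)=s/r,\qquad|s|<1 .
\]
Let $\mathcal P(D)$ be the class of complex measures $\fm$ on configurations such that $\sum_\eta\fm(\eta)\prod_x\ell_x(\eta(x))\neq0$ whenever all the $\ell_x$ are admissible. Equivalently, the multi-affine polynomial
\[
p_\fm(s)=\sum_\eta\fm(\eta)\prod_x\ell^{s_x}(\eta(x))
\]
has no zeros in the open unit polydisc. By Hurwitz's theorem, a non-zero limit of elements of $\mathcal P(D)$ belongs to $\mathcal P(D)$. The indicators of $0$ and of $1$ are admissible, so $\fm\in\mathcal P(D)$ implies $\fm(\eta)\ne0$ for all $\eta$.

\emph{Step 1: a reservoir bond preserves $\mathcal P(D)$.} The map $\zeta\mapsto\zeta/(1+\zeta)$ sends $D$ onto a disc $\widetilde D$ containing all values of $b$. Admissibility means that $(1-q)\ell(0)+q\ell(1)\ne0$ for $q\in\widetilde D$. Applying to $\ell$ the semigroup of a reservoir bond replaces $q$ in this expression by $\theta q+(1-\theta)b_y$, for some $\theta\in[0,1]$. This point lies in $\widetilde D$ by convexity.

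\emph{Step 2: a bulk bond preserves $\mathcal P(D)$.} This is the partial symmetrization theorem of \cite{BBL,BB}; we include a proof. The semigroup of the bond replaces $p_\fm$ by a convex combination of $p_\fm$ and the polynomial with two variables exchanged. Fix the other variables and rescale these two. It is then enough to consider
\[
A+Bs+B's'+Ess'
\]
without zeros in the closed unit bidisc. In that case $|B|,|B'|<|A|$, and $|A+Bs|>|B'+Es|$ for $|s|=1$. The last condition is equivalent to
\begin{equation}\label{bidisc}
|A|^2-|E|^2+|B|^2-|B'|^2>2\,\big|\overline AB-\overline{B'}E\big| .
\end{equation}
By symmetry, \eqref{bidisc} also holds with $B$ and $B'$ exchanged. Replace $B,B'$ by $B_\theta=\theta B+(1-\theta)B'$ and $B'_\theta=\theta B'+(1-\theta)B$. The left side of \eqref{bidisc} is affine in $\theta$ and the right side is convex, so the inequality holds for all $\theta\in[0,1]$. Since $|B_\theta|<|A|$, the maximum modulus principle gives $|B'_\theta+Es|<|A+B_\theta s|$ for $|s|\le1$. Hence the new polynomial has no zeros in the closed bidisc.

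\emph{Step 3: conclusion.} By Trotter's formula and the invertibility of $P_t$, the map $\fm\mapsto\fm P_t$ preserves $\mathcal P(D)$. The product measure with densities $b_x$ belongs to $\mathcal P(D)$. Letting $t\to\infty$, we get $\mu\in\mathcal P(D)$.

Choose concentric discs $D_0\subset\dots\subset D_n$ as above, with strictly increasing radii. Choose $\delta>0$ such that $e^zD_{j-1}\subset D_j$ for $|z|\le2\delta$. If $|h_x|\le2\delta$ for all $x$, then multiplication by $e^{h\cdot\eta}$, which we denote by $M_h$, maps $\mathcal P(D_{j-1})$ into $\mathcal P(D_j)$. For $t_1\le\dots\le t_n$, the definition of the adjoint process gives
\[
\mu(\eta)\,\mathcal Z(h)=\big(\mu\,M_{h_n}P_{t_n-t_{n-1}}M_{h_{n-1}}\cdots M_{h_1}P_{t_1}\big)(\eta).
\]
The measure on the right is in $\mathcal P(D_n)$, so $\mathcal Z(h)\ne0$ when $|h_{j,x}|\le2\delta$. There $\operatorname{Re}\log\mathcal Z\le2n\delta|\Lambda_N|$. The Borel--Carath\'eodory inequality for $z\mapsto\log\mathcal Z(zh)$ gives $|\log\mathcal Z(h)|\le C_nN^d$ when $|h_{j,x}|\le\delta$.

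Finally, let $X$ be the expectation in \eqref{local} divided by $\mathcal Z(h)$. Apply what we have proved to $n+1$ times, decreasing $\delta$ if necessary. It shows that $1+(e^z-1)X\ne0$ for $|z|\le\delta$. The values $e^z-1$ cover a fixed disc around $0$, so $X$ is bounded.\qed

\section{Results on the forward--backward system}\label{s:pde}

\subsection{Existence}

Let $e^{t\Delta}$ be the Dirichlet heat semigroup. Testing with its eigenfunctions, we see that \eqref{weak} is equivalent to
\begin{equation}\label{mild}
m_t=e^{t\Delta}m_0-\int_0^te^{(t-s)\Delta}\dv J_s\,ds,\qquad\text{where }\ \|e^{t\Delta}\dv J\|_{L^2}\le t^{-1/2}\|J\|_{L^2}.
\end{equation}
In particular, $m$ is continuous in $L^2(\Omega)$.

\begin{lemma}\label{l:FP}
Let $\gamma\in\cM$ and let $\nabla\varphi$ be bounded. The first equation of \eqref{sys} has a unique solution $\rho\in C([0,\infty),\cM)$. If $\gamma_n\to\gamma$, and $\nabla\varphi^n\to\nabla\varphi$ uniformly on bounded time intervals, then $\rho^n_t\to\rho_t$ in $L^2$ for all $t>0$.
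\end{lemma}

\begin{proof}
Replace $\chi$ by its positive part, which is bounded and Lipschitz on $\RR$, and solve \eqref{mild} by Picard iteration. Then $\rho-b\in L^2(0,T;H^1_0)$, with time derivative in $L^2(0,T;H^{-1})$. Testing with $(\rho-1)^+$ and $\rho^-$ shows that $0\le\rho\le1$. For two solutions, \eqref{mild} gives
\[
\|\rho^n_t-\rho_t\|_{L^2}\le\|e^{t\Delta}(\gamma_n-\gamma)\|_{L^2}+C\int_0^t\frac{\|\rho^n_s-\rho_s\|_{L^2}+\|\nabla\varphi^n_s-\nabla\varphi_s\|_\infty}{\sqrt{t-s}}\,ds .
\]
Uniqueness and continuity follow from the compactness of $e^{t\Delta}$, Fatou's lemma and Gronwall's lemma for singular kernels.
\end{proof}

\begin{lemma}\label{l:HJ}
Let $\rho:[0,\infty)\times\Omega\to[0,1]$ be measurable and let $A=\beta+f\mathbf 1_{\{t<\tau\}}$. There is a unique $w\in\WW$ such that $\varphi=A+w$ solves the second equation of \eqref{sys}. The norm $\|w\|_\WW$ is bounded in terms of $\Omega,b,p$ and an upper bound for $\|f\|_{C^2}$. If $\rho^n\to\rho$ weakly-$*$, then $(\varphi^n,\nabla\varphi^n)\to(\varphi,\nabla\varphi)$ uniformly on bounded time intervals.
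\end{lemma}

\begin{proof}
We use the continuation argument of Amann and Crandall \cite{AC}. For $\sigma\in[0,1]$ we look for a solution $\varphi^\sigma=\sigma A+w^\sigma$ with $w^\sigma\in\WW$. For $\sigma=0$ we take $w^0=0$.

The difference of two solutions $\varphi^\sigma,\varphi^{\sigma'}$ solves, on $(\tau,\infty)$ and on $(0,\tau)$, the homogeneous linear equation with drift $\chi'(\rho)\nabla(\varphi^\sigma+\varphi^{\sigma'})$. By Lemma \ref{l:max},
\[
\|\varphi^\sigma-\varphi^{\sigma'}\|_\infty\le|\sigma-\sigma'|\,(\|\beta\|_\infty+\|f\|_\infty).
\]
This gives uniqueness. It also shows that $\omega=w^{\sigma'}-w^\sigma$ satisfies $\|\omega\|_\infty\le C|\sigma-\sigma'|$. Moreover,
\[
|\partial_t\omega+\Delta\omega|\le C(1+|\nabla\omega|^2+|\nabla w^\sigma|^2).
\]
Apply Lemma \ref{l:max} with zero drift, and the Gagliardo--Nirenberg inequality $\|\nabla\omega\|^2_{L^{2p}(\Omega)}\le C\|\omega\|_\infty\|\omega\|_{W^{2,p}(\Omega)}$. We obtain
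\[
\|\omega\|_\WW\le C\big(1+|\sigma-\sigma'|\,\|\omega\|_\WW+\|w^\sigma\|^2_\WW\big).
\]
If $|\sigma-\sigma'|\le1/(2C)$, the middle term can be absorbed. After finitely many such steps, we get a uniform bound for $\|w^\sigma\|_\WW$ on any interval $[0,\sigma_*)\subset[0,1]$ on which solutions exist.

A bounded sequence in $\WW$ has a subsequence that converges, on bounded time intervals, weakly in $W^{2,1}_p$ and uniformly together with the gradients. So there is a solution for $\sigma_*$. The left side of the equation is a $C^1$ map of $(\sigma,w)\in\RR\times\WW$ into $\LL$, and its derivative in $w$ is invertible by Lemma \ref{l:max}. By the implicit function theorem, the solution continues beyond $\sigma_*$. Hence we reach $\sigma=1$.

The last claim follows from the same compactness and from uniqueness, because $\chi'(\rho)=1-2\rho$ is affine in $\rho$.
\end{proof}

\begin{proposition}\label{p:exist}
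For every $\gamma\in\cM$ and every source $(\tau,f)$, the system \eqref{sys} has a solution.
\end{proposition}

\begin{proof}
The measurable functions $\rho:[0,\infty)\times\Omega\to[0,1]$ form a convex set, which is compact and metrizable in the weak-$*$ topology. Map $\rho$ to $\varphi$ by Lemma \ref{l:HJ}, and then $\varphi$ to a new density by Lemma \ref{l:FP}. The composition is continuous. By the Schauder--Tychonoff theorem, it has a fixed point.
\end{proof}

\subsection{Linearization}

\begin{proof}[Proof of Proposition \ref{p:lin}]
Let $(m,k)$ and $(m',k')$ be two solutions of \eqref{lin}. Since $m$ is bounded, an approximation by smooth functions allows us to use $k'$ as a time-dependent test function in \eqref{weak}. Away from the times of the sources,
\begin{equation}\label{energy}
\frac d{dt}\ip{m}{k'}=2\ip{\chi(\rho)\nabla k}{\nabla k'}+2\ip{|\nabla\varphi|^2m}{m'} .
\end{equation}
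First take the two solutions equal. As $\ip mk$ is bounded, $|\nabla\varphi|^2m^2$ is integrable on $[r,\infty)\times\Omega$. The right side of the equation for $k$ is thus bounded and square integrable, so its $\LL$-norm on $[t,\infty)$ tends to $0$ as $t\to\infty$. By Lemma \ref{l:max}, $\|k_t\|_\infty\to0$.

For a solution without source, \eqref{energy} now gives $2\int_r^\infty\ip{|\nabla\varphi|^2}{m^2}\,dt\le-\ip{m_r}{k_r}$. We use Lemma \ref{l:max} twice, first to bound $k_r$ by $C\|m\|_\infty$, and conclude that
\begin{equation}\label{stab}
\|k\|_\WW\le C\|m_r\|_{L^1}^{1/p},
\end{equation}
where $C$ depends on an upper bound for $\|m\|_\infty$. If $m_r=0$, then $k=0$, and $m=0$ by \eqref{mild} and Gronwall's lemma. This proves uniqueness.

Next, the right side of \eqref{energy} is symmetric in the two solutions. Hence $\ip{m'}{k}-\ip{m}{k'}$ is constant between source times, and it vanishes at infinity. In the situation of \eqref{dual}, with $r<\tau$, it equals $\ip{m'_r}{k_r}$ at time $r$ and $\ip{m'_\tau}{f}$ at time $\tau-$. This proves \eqref{dual}.

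It remains to prove existence. If $r=\tau$, the solution is zero. Otherwise we may assume $r=0$, by starting from the profile $\rho_r$. For small real $z\neq0$, let $(\rho^z,\varphi^z)$ solve \eqref{sys} with source $(\tau,zf)$, and set
\[
m^z=(\rho^z-\rho)/z,\qquad k^z=(\varphi^z-\varphi)/z .
\]
By \eqref{local} and Schwarz's lemma, the means of $\eta_s(x)$ under $\PP^{zf}_{\eta^N}$ and $\PP^*_{\eta^N}$ differ by at most $C|z|$, uniformly in $N,s,x$. Proposition \ref{p:ent} then gives $\|m^z\|_\infty\le C$. Subtracting the equations,
\begin{gather*}
\partial_tm^z=\Delta m^z-2\dv\big((1-\rho-\rho^z)\,m^z\nabla\varphi^z+\chi(\rho)\nabla k^z\big),\\
\partial_tk^z+\Delta k^z+\chi'(\rho)\nabla(\varphi^z+\varphi)\cdot\nabla k^z=2|\nabla\varphi^z|^2m^z .
\end{gather*}
By Lemmas \ref{l:HJ} and \ref{l:max}, $\|k^z-f\mathbf 1_{\{t<\tau\}}\|_\WW\le C$. In particular, $\rho^z\to\rho$ and $\nabla\varphi^z\to\nabla\varphi$ uniformly as $z\to0$. By compactness, $(m^z,k^z)$ has weak limit points, and each of them solves \eqref{lin} with source $(\tau,f)$ and $m_0=0$.
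\end{proof}

The bounds just obtained for $\|m\|_\infty$ and $\|k-f\mathbf 1_{\{t<\tau\}}\|_\WW$ do not depend on $r$ or $\tau$.

\begin{lemma}\label{l:cov}
For $f,g\in C_c^\infty(\Omega)$ and $s,\tau>0$,
\[
\frac d{dz}\Big|_{z=0}\ip{g}{\rho^z_s}=2\int_0^{s\wedge\tau}\big\langle\chi(\rho_r)\nabla\Gamma_{r,\tau}f,\nabla\Gamma_{r,s}g\big\rangle\,dr .
\]
\end{lemma}

\begin{proof}
For $0\le r\le s\wedge\tau$, let $(m^{(r)},k^{(r)})$ be the solution on $[r,\infty)$ with source $(\tau,f)$ and $m^{(r)}_r=0$. Put $\Theta(r)=\ip{g}{m^{(r)}_s}$. Then $\Theta(s\wedge\tau)=0$. By the previous proof, uniqueness and \eqref{weak}, the derivative in the statement equals $\Theta(0)$.

Let $r<r'\le s\wedge\tau$. On $[r',\infty)$, the difference of the solutions started at $r$ and at $r'$ has no source. Its initial value is $m^{(r)}_{r'}$, whose $L^2$-norm is $O(\sqrt{r'-r})$ by \eqref{mild}. By \eqref{stab} and the continuity of $k^{(r)}$ and $\nabla k^{(r)}$, we get $\Gamma_{r',\tau}f\to\Gamma_{r,\tau}f$ in $C^1(\overline\Omega)$ as $r'\downarrow r$. The same argument applies to $\Gamma_{r',s}g$.

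Moreover, \eqref{dual} and \eqref{mild} give
\[
\Theta(r)-\Theta(r')=\big\langle\Gamma_{r',s}g,m^{(r)}_{r'}\big\rangle=\int_r^{r'}\big\langle J_t,\nabla e^{(r'-t)\Delta}\Gamma_{r',s}g\big\rangle\,dt,
\]
where $J=2\chi'(\rho)m^{(r)}\nabla\varphi+2\chi(\rho)\nabla k^{(r)}$. The field $J$ is bounded, and $e^{t\Delta}$ is a strongly continuous contraction semigroup on $H^1_0$. Hence $\Theta$ is Lipschitz. As $t\downarrow r$, $J_t\to2\chi(\rho_r)\nabla\Gamma_{r,\tau}f$ in $L^2$. So the right derivative of $\Theta$ at $r$ is $-2\ip{\chi(\rho_r)\nabla\Gamma_{r,\tau}f}{\nabla\Gamma_{r,s}g}$. Integrating in $r$ gives the result.
\end{proof}

\appendix

\section{Maximum principle}

We use the following facts from \cite[Chapters III and IV]{LSU}, in particular Theorem IV.9.1. Let $B$ be a bounded measurable vector field, let $\mathcal L=\partial_t+\Delta+B\cdot\nabla$, and let $I$ be a bounded interval. For $g\in L^p(I\times\Omega)$, the equation $\mathcal Lw=g$ with zero terminal and boundary values has a unique solution in $W^{2,1}_p(I\times\Omega)$. Its norm is at most $C\|g\|_{L^p}$, where $C$ depends only on $\Omega,p,|I|$ and $\|B\|_\infty$. The comparison principle holds in this class.

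\begin{lemma}\label{l:max}
Let $w$ be bounded, of class $W^{2,1}_p$ on bounded time intervals, and such that $\mathcal Lw=0$ on $(s,t)\times\Omega$. If $t<\infty$, then $|w|$ is bounded by its supremum over the lateral boundary and time $t$. If $t=\infty$, it is bounded by its supremum over the lateral boundary. Moreover, $\mathcal L:\WW\to\LL$ is invertible, and the norm of its inverse is bounded in terms of $\Omega,p$ and $\|B\|_\infty$.
\end{lemma}

\begin{proof}
The case $t<\infty$ is the comparison principle. Choose $R$ with $\Omega\subset\{|u_1|<R\}$, let $a=\|B\|_\infty+1$, and put $h(u)=2e^{aR}-e^{au_1}$. Then $e^{aR}\le h\le2e^{aR}$, and $\Delta h+B\cdot\nabla h\le-\lambda h$ with $\lambda=ae^{-2aR}/2$. So $e^{\lambda t}h$ is a supersolution, and by comparison
\begin{equation}\label{decay}
\|w_s\|_\infty\le\sup_{(s,t)\times\partial\Omega}|w|+2e^{-\lambda(t-s)}\|w_t\|_\infty .
\end{equation}
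Letting $t\to\infty$ gives the second claim, and also the injectivity of $\mathcal L$.

Given $g\in\LL$, let $w^n$ solve $\mathcal Lw^n=g\mathbf 1_{[n,n+1)}$ with zero boundary values and $w^n=0$ after time $n+1$. On $[n,n+1]$ we have $|w^n|\le C\|g\|_\LL$. By \eqref{decay}, $\|w^n_s\|_\infty\le Ce^{-\lambda(n-s)}\|g\|_\LL$ for $s\le n$. Hence the partial sums of $\sum_nw^n$ are bounded by $C\|g\|_\LL$ and converge locally uniformly. Multiplying them by a cut-off function in time and using the estimate on intervals of length two, we bound them in $\WW$ by $C\|g\|_\LL$. The limit $w$ satisfies the same bound, and $\mathcal Lw=g$.
\end{proof}

\section{Replacement lemma}

The following is a version of the super-exponential estimate of \cite{KOV,MFT03,FLM}. We prove it for a general domain.

\begin{lemma}\label{l:RL}
Let $a_t(u)$ be bounded, measurable, and continuous in $u\in\overline\Omega$ uniformly in $t\in[0,T]$. Let $\lambda^N_{t,x}$ be uniformly bounded and measurable in $t$. For $1\le i\le d$ set
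\begin{align*}
W_t(\eta)={}&N^{-d}\sum_{x,\,x+e_i\in\Lambda_N}a_t(x/N)\big(\eta(x)-\eta(x+e_i)\big)^2-2\big\langle a_t,\chi(\pi^N(\eta)^\epsilon)\big\rangle\\
&+N^{1-d}\sum_{x\in\partial\Lambda_N}\lambda^N_{t,x}\big(\eta(x)-b_x\big).
\end{align*}
Then $\int_0^TW_t(\eta_t)\,dt\simeq0$.
\end{lemma}

\begin{proof}
Let $\fm$ be a probability measure on configurations. For a bulk bond and a reservoir bond, respectively, set
\begin{align*}
\mathcal D_{xy}&=\sum_\eta\Big(\sqrt{\fm(\eta^{x,y})}-\sqrt{\fm(\eta)}\Big)^2,\\
\mathcal D_{xy}&=\sum_{\eta:\,\eta(x)=0}\Big(\sqrt{b_y\fm(\eta)}-\sqrt{(1-b_y)\fm(\eta^x)}\Big)^2 .
\end{align*}
Let $\mathcal D$ be $N^{2-d}$ times the sum of $\mathcal D_{xy}$ over all bonds. We claim that, uniformly in $\fm$ and $t$,
\begin{equation}\label{RL1}
|E_\fm W_t|\le C(\epsilon+N^{-1/2})\sqrt{\mathcal D}+C\epsilon+o(1).
\end{equation}

For a reservoir bond, the Cauchy--Schwarz inequality gives $|E_\fm\eta(x)-b_y|\le2\sqrt{\mathcal D_{xy}}$. There are $O(N^{d-1})$ such bonds, so the last term of $W_t$ contributes at most $CN^{-1/2}\sqrt{\mathcal D}+C/N$.

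Let $Q=\mathbb Z^d\cap[-\epsilon N,\epsilon N]^d$. Up to an error $C\epsilon+o(1)$, the first two terms of $W_t$ equal the average over $z\ne z'$ in $Q$ of
\[
N^{-d}\sum_{x:\,x+Q\subset\Lambda_N}a_t(x/N)\Big[\big(\eta(x)-\eta(x+e_i)\big)^2-\big(\eta(x+z)-\eta(x+z')\big)^2\Big].
\]
Fix a product of at most $C\epsilon N$ nearest-neighbour transpositions of $Q$ that sends $\{0,e_i\}$ to $\{z,z'\}$, and translate it by $x$. The transposition of a bond $e$ changes $\fm$ by at most $2\sqrt{\mathcal D_e}$ in $\ell^1$-norm. The translates of a given bond $e$ are distinct, so $N^{-d}\sum_x\sqrt{\mathcal D_{e+x}}\le CN^{-1}\sqrt{\mathcal D}$. Summing over the transpositions proves \eqref{RL1}.

Let $\nu$ be the product measure with densities $b_x$ and let $F=\sqrt{\fm/\nu}$. We compute $\ip{F}{L_NF}_\nu$ bond by bond. A bulk bond contributes $-\frac12N^2\mathcal D_{xy}$ and a reservoir bond contributes $-N^2\mathcal D_{xy}$. In both cases there is an additional term, bounded by $CN^2(\cosh\frac{\beta_x-\beta_y}2-1)\le C$. Thus
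\begin{equation}\label{RL2}
\ip{F}{L_NF}_\nu\le N^d\big(C-\tfrac12\mathcal D\big).
\end{equation}

Let $K>0$. By time reversal and the bound $\mu\le e^{CN^d}\nu$, it suffices to consider the forward process started from $\nu$, with $W_{T-t}$ in place of $W_t$. Differentiating the $L^2(\nu)$-norm of the solution of the Feynman--Kac equation, which does not require $\nu$ to be stationary, we obtain
\[
\log\EE^*_\mu\exp\Big\{\pm KN^d\int_0^TW_t\,dt\Big\}\le CN^d+\int_0^T\sup_\fm\big\{\pm KN^dE_\fm W_t+\ip{F}{L_NF}_\nu\big\}\,dt .
\]
By \eqref{RL1} and \eqref{RL2}, the right side is at most $CN^d(1+K^2\epsilon^2+K\epsilon+o(1))$, with $C$ independent of $K$ and $\epsilon$. Apply Chebyshev's inequality, and let $N\to\infty$, then $\epsilon\to0$, then $K\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} H. Amann and M. G. Crandall, On some existence theorems for semi-linear elliptic equations, \emph{Indiana Univ. Math. J.} 27 (1978).

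\bibitem{MFT02} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, Macroscopic fluctuation theory for stationary non-equilibrium states, \emph{J. Stat. Phys.} 107 (2002); arXiv:cond-mat/0108040.

\bibitem{MFT03} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, Large deviations for the boundary driven symmetric simple exclusion process, \emph{Math. Phys. Anal. Geom.} 6 (2003); arXiv:cond-mat/0307280.

\bibitem{Lagr} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, Lagrangian phase transitions in nonequilibrium thermodynamic systems, \emph{J. Stat. Mech.} (2010), L11001.

\bibitem{MFT15} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, Macroscopic fluctuation theory, \emph{Rev. Mod. Phys.} 87 (2015); arXiv:1404.6466.

\bibitem{BG} T. Bodineau and G. Giacomin, From dynamic to static large deviations in boundary driven exclusion particle systems, \emph{Stochastic Process. Appl.} 110 (2004).

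\bibitem{BB} J. Borcea and P. Br\"and\'en, The Lee--Yang and P\'olya--Schur programs. II. Theory of stable polynomials and applications, \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett, Negative dependence and the geometry of polynomials, \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{BEL} A. Bouley, C. Erignoux and C. Landim, Steady state large deviations for one-dimensional, symmetric exclusion processes in weak contact with reservoirs, arXiv:2107.06606.

\bibitem{Bryc} W. Bryc, A remark on the connection between the large deviation principle and the central limit theorem, \emph{Statist. Probab. Lett.} 18 (1993).

\bibitem{DLS} B. Derrida, J. L. Lebowitz and E. R. Speer, Large deviation of the density profile in the steady state of the open symmetric simple exclusion process, \emph{J. Stat. Phys.} 107 (2002).

\bibitem{ELS} G. Eyink, J. L. Lebowitz and H. Spohn, Lattice gas models in contact with stochastic reservoirs: local equilibrium and relaxation to the steady state, \emph{Comm. Math. Phys.} 140 (1991).

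\bibitem{Farfan} J. Farfan, Static large deviations of boundary driven exclusion processes, arXiv:0908.1798.

\bibitem{FLM} J. Farfan, C. Landim and M. Mourragui, Hydrostatics and dynamical large deviations of boundary driven gradient symmetric exclusion processes, \emph{Stochastic Process. Appl.} 121 (2011).

\bibitem{IS} D. Iagolnitzer and B. Souillard, Lee--Yang theory and normal fluctuations, \emph{Phys. Rev. B} 19 (1979).

\bibitem{KOV} C. Kipnis, S. Olla and S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LMO} C. Landim, A. Milan\'es and S. Olla, Stationary and nonequilibrium fluctuations in boundary driven exclusion processes, \emph{Markov Process. Related Fields} 14 (2008).

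\bibitem{LL} J.-M. Lasry and P.-L. Lions, Mean field games, \emph{Jpn. J. Math.} 2 (2007).

\bibitem{Liggett} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{LV} T. M. Liggett and A. Vandenberg-Rodes, Stability on $\{0,1,2,\dots\}^S$: birth-death chains and particle systems, in \emph{Notions of Positivity and the Geometry of Polynomials}, Birkh\"auser, 2011.

\bibitem{Spohn} H. Spohn, Long range correlations for stochastic lattice gases in a non-equilibrium steady state, \emph{J. Phys. A} 16 (1983).

\end{thebibliography}

\end{document}
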